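\documentclass[11pt, reqno, oneside]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{tikz-cd}
\usepackage[margin=1in,letterpaper]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{nul}{}[section]
\newtheorem{dfn}[nul]{Definition}
\newtheorem{rmk}[nul]{Remark}
\newtheorem{cnv}[nul]{Convention}
\theoremstyle{plain}
\newtheorem{thm}[nul]{Theorem}
\newtheorem{prop}[nul]{Proposition}
\newtheorem{lem}[nul]{Lemma}
\newtheorem{cor}[nul]{Corollary}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rb}{\bar{\rho}}
\newcommand{\Pb}{\overline{P}}
\newcommand{\pp}{\langle p\rangle}
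\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title{On the Bousfield classes of $\mathbb{E}_m$-ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $\EE_{6k}$-ring in which $v_h^k$ vanishes modulo $(p,v_1,\dots,v_{h-1})$ is $K(n)$-acyclic for every $n\ge h$. For $p>2k+1$, we prove that an $\EE_{2k}$-ring with $p^k=0$ is $K(n)$-acyclic for every $n$, and here $2k$ is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In an $\EE_\infty$-ring, chromatic acyclicity propagates upward. By theorems of Mathew--Naumann--Noel \cite{MNN} for $h=0$ and Hahn \cite{Hahn} for $h>0$, a $K(h)$-acyclic $\EE_\infty$-ring is $K(n)$-acyclic for every finite $n\ge h$. The same statement for $\EE_m$-rings is false for each finite $m$ \cite{HahnEn,Burklund}. We show that a finite $m$ does suffice once the nilpotence of $v_h$ is quantified, and that this $m$ can be chosen independently of $h$, $n$ and $p$.

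We work $p$-locally, with $v_0=p$ and $I_h=(v_0,\dots,v_{h-1})\subset\pi_*MU$. For $k\ge1$, say that a ring spectrum $R$ has \emph{$v_h$-exponent at most $k$} if $v_h^k$ maps to zero in $\pi_*(MU/I_h\otimes R)$. When $h=0$, this holds if $p^k=0$ in $\pi_0R$. Since $v_h^{-1}MU/I_h$ has the Bousfield class of $K(h)$ \cite[Theorem 2.1]{Ravenel}, a ring is $K(h)$-acyclic exactly when its $v_h$-exponent is finite.

\begin{thm}\label{thm:main}
An $\EE_{6k}$-ring of $v_h$-exponent at most $k$ is $K(n)$-acyclic for all $h\le n<\infty$. If $p$ is odd, $6k$ may be replaced by any integer $m\ge 2k\cdot\frac{p-1}{p-2}$.
\end{thm}

At $h=0$ this gives an exact answer for large primes. Following \cite{HahnEn}, for $n\ge1$ let $f_p(k,n)$ be the least $m$ such that every $\EE_m$-ring with $p^k=0$ is $K(n)$-acyclic.

\begin{thm}\label{thm:sharp}
For all $k,n\ge1$ we have $f_2(k,n)\le 6k$. If $p$ is odd, then $f_p(k,n)$ is even and
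\[2k\le f_p(k,n)<2k\cdot\frac{p-1}{p-2}+1.\]
In particular, if $p>2k+1$, then $f_p(k,n)=2k$ at every height $n$.
\end{thm}

The lower bound is due to Hahn \cite[Theorem 1.5]{HahnEn}. By \cite[Theorem 1.4]{HahnEn}, a bound on $f_p(k,n)$ that is uniform in $n$ is equivalent to a nilpotence criterion for $p^k$-torsion. We thus obtain a version of May's nilpotence conjecture at finite levels of commutativity:

\begin{cor}
Let $R$ be an $\EE_{6k}$-ring, or an $\EE_{2k}$-ring if $p>2k+1$. If $x\in\pi_*R$ satisfies $p^kx=0$ and has nilpotent image in $H_*(R;\Fp)$, then $x$ is nilpotent.
\end{cor}

The proof of Theorem \ref{thm:main} uses only a finite skeleton of the $p$th extended power.

\begin{dfn}
Fix $J\ge1$, and let $W\subset\mathbb{C}^J$ be the unit sphere, on which $C_p$ acts by scalars. A \emph{$D_{p,J}$-algebra} is a spectrum $R$ with a homotopy unital multiplication, together with a Borel $C_p$-equivariant map
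\[R^{\otimes p}\to R^W\]
whose restriction to $\Sph=\Sph^{\otimes p}$ is equivariantly homotopic to the unit $\Sph\to R\to R^W$.
\end{dfn}

\begin{thm}\label{thm:main-ii}
Suppose that $J\ge 3k$ if $p=2$, and that $J\ge(p-1)\bigl(k\frac{p-1}{p-2}-\frac12\bigr)$ if $p$ is odd. Then a $D_{p,J}$-algebra of $v_h$-exponent at most $k$ is $K(n)$-acyclic for all $h\le n<\infty$.
\end{thm}

A $D_p$-algebra in the sense of \cite{Hahn} is a $D_{p,J}$-algebra for every $J$. So Theorem \ref{thm:main-ii} contains the main theorem \cite[Theorem 1.3]{Hahn} of that paper.

\begin{rmk}
Linear growth in $k$ is necessary at every height $h$. By Burklund's theorem \cite[Theorem 1.4]{Burklund}, $MU/v_h^k$ is an $\EE_{k-1}$-ring. It has $v_h$-exponent at most $k$, and it is not $K(n)$-acyclic for any $n>h$.
\end{rmk}

Here is an outline of the argument. As in \cite{MNN,Hahn}, we pass to Morava $E$-theory of height $n$ and apply the weight $p$ power operation repeatedly, shrinking a relation until it reads $1=0$. Those papers return to a relation in $E_0$ after each step, by expanding in a basis of the $E$-cohomology of $BC_p$. This involves cells of $BC_p$ in dimensions of order $p^n$. We instead keep our relations in Artinian quotients of a regular local ring $\Lambda$ of dimension $n-h$. In Section \ref{sec:chain} we construct over $\Lambda$ a long chain of isogenies of degree $p$ whose derivatives are monomials. In Section \ref{sec:power} we show that a monomial relation at the target of such an isogeny implies one at its source. In Section \ref{sec:end} we walk down the chain. Each step only requires control of the exponent of a single variable, and that exponent is bounded by a geometric series. This is why $n$ does not appear in the bounds.

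\begin{rmk}
The equality $f_p(1,n)=2$ comes from the Hopkins--Mahowald theorem. In \cite{HahnEn}, which takes up questions from \cite{MNN}, Hahn proves $f_p(k,1)\le 2k$ and $f_2(2,2)\le12$. He asks for the asymptotics of $f_p(k,n)$ (Question 4), and whether there is a nonzero $K(2)$-local $\EE_4$-ring with $p^2=0$ (Question 3). Theorem \ref{thm:sharp} and Burklund's examples show that the growth is linear in $k$ and bounded in $n$. The theorem also shows that there is no such $\EE_4$-ring for $p\ge7$. To our knowledge, boundedness in $n$ was not known for any $k\ge2$. The Nullstellensatz of Burklund--Schlank--Yuan \cite{BSY} strengthens \cite{Hahn} in a different direction; it concerns $\EE_\infty$-rings, and we do not use it.
\end{rmk}

\begin{rmk}
One would like to know whether $m=2k$ suffices in Theorem \ref{thm:main} for all $p$ and $h$. We prove this only for $h=0$ and $p>2k+1$. In general our bound exceeds $2k$ by a factor of $3$ at $p=2$ and, up to rounding, by a factor of $\frac{p-1}{p-2}$ at odd primes.
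\end{rmk}

\section{Morava $E$-theory and a chain of isogenies}\label{sec:chain}

Fix a prime $p$ and integers $n>h\ge0$, and put $r=n-h$. Let $E$ be the height $n$ Morava $E$-theory over $\Fbar$, with its $\EE_\infty$-structure. The maximal ideal of $E_0$ is $\mm=(u_0,\dots,u_{n-1})$, where $u_0=p$.

\begin{cnv}
We choose a coordinate $z\in E^0(BS^1)$ whose formal group law $F$ satisfies
\[[p](z)\equiv u_\alpha z^{p^\alpha}\quad\text{modulo }(u_0,\dots,u_{\alpha-1},z^{p^\alpha+1})\]
for $0\le\alpha\le n$, with $u_n$ a unit. The series $\pp(z)=[p](z)/z$ generates the transfer ideal of $E^0(BC_p)=E_0[[z]]/[p](z)$. The weight $p$ power operation therefore induces a ring homomorphism
\[P:E_0\to\cO=E_0[[z]]/\pp(z).\]
We write $b\sim b'$ if $b$ and $b'$ differ by a unit factor.
\end{cnv}

The following facts are known; compare \cite[Proposition 4.5]{Hahn} for the last.

\begin{lem}\label{lem:P}
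\begin{enumerate}
\item Over $\cO$ there is a homomorphism $F\to P^*F$ whose power series is a unit multiple of $\prod_{l=0}^{p-1}(\xi+_F[l](z))$.
\item For $b\in E_0$, we have $P(b)\equiv b^p$ modulo $z^{p-1}$.
\item We have $P(u_{n-1})-u_{n-1}^p\sim z^{p-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Statement (1) is due to Ando \cite{Ando}; see also \cite[\S3]{AHS}.

The ring $\cO$ is regular local, with $\cO/z=E_0/p$. The element $P(b)-b^p$ is divisible by $z$ and is invariant under $z\mapsto[l](z)$ for $l\in\Fp^\times$. As $l$ acts on $(z^i)/(z^{i+1})$ by $l^i$, (2) follows.

For $n=1$, (3) holds because $p\sim z^{p-1}$. For $n>1$, by (2) we may check it in the quotient
\[\Fbar[[u_{n-1},z]]\big/\bigl([p](z)/z^{p^{n-1}}\bigr).\]
This is a discrete valuation ring with uniformizer $z$, in which $u_{n-1}$ has valuation $p^n-p^{n-1}$. The homomorphism in (1) has derivative $c\sim z^{p-1}$ and commutes with $p$-series. Comparing lowest terms gives $cu_{n-1}=P(u_{n-1})c^{p^{n-1}}$. So $P(u_{n-1})$ has valuation $p-1$, which is less than that of $u_{n-1}^p$.
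\end{proof}

\begin{dfn}
Let $(\Lambda,\nn)$ be a complete regular local ring with residue field $\Fbar$ and a chosen regular system of parameters $X_1,\dots,X_r$. A \emph{monomial} is a product of powers of the $X_j$, and $\deg_j$ denotes the exponent of $X_j$. A \emph{point} is a local homomorphism $\gamma:E_0\to\Lambda$ that is an isomorphism on residue fields. If $\zeta\in\nn$ is a root of $\gamma^*\pp$, then $\gamma$ extends to $\cO$ by $z\mapsto\zeta$. Composing with $P$ gives a new point, denoted $\gamma^\zeta$.
\end{dfn}

Put $s=3$ if $p=2$, and $s=\frac{p-1}{p-2}$ if $p$ is odd.

\begin{prop}\label{prop:chain}
There are a ring $\Lambda$ as above and a monomial $w\in\Lambda$ with the following property. For every positive multiple $M$ of $r$, there are points $\gamma_i$ for $-M\le i\le r$, and elements $\zeta_i$ and monomials $w_i$ for $-M<i\le r$, such that:
\begin{enumerate}
\item $\gamma_i=\gamma_{i-1}^{\zeta_i}$, and $\zeta_i$ is a unit times the square of a nonconstant monomial.
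\item $\gamma_i(u_{n-1})\sim\zeta_i^{p-1}\sim w_i$, and $\gamma_i(\mm)\subset(w_i)$.
\item If $p$ is odd or $i\equiv1$ modulo $r$, then $\gamma_{i-1}(\mm)\subset(\zeta_i)$. Otherwise $\gamma_{i-1}(\mm)\subset w_i^{1/2}\nn$.
\item $\gamma_r(u_\alpha)=0$ for $\alpha<h$, and $\gamma_r(u_h)\sim w$.
\item For each $i$ there is a $j$ with $\deg_jw<s\deg_jw_i$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The monomials.} For $i\in\mathbb{Z}$ put $d_i=p-1$, except that $d_i=2$ when $p=2$ and $i\not\equiv1$ modulo $r$. Let $D=2(p-1)p^nd_1\cdots d_r$. For $1\le i\le r$, define $w_i$ by
\[\deg_jw_i=\frac{D}{d_jd_{j-1}\cdots d_{j-l+1}},\qquad\text{where }0\le l<r\text{ and }l\equiv j-i\text{ modulo }r.\]
Put $q=p^h$, extend the definition to $i\le0$ by $w_{i-r}=w_i^q$, and let $w=w_1\cdots w_r$. Summing a geometric series gives $\deg_jw<sD$; at $p=2$ the bound is $1+1+\frac12+\frac14+\cdots$. Since $\deg_jw_i\ge D$ when $j\equiv i$, (5) follows. We also have
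\begin{equation}\label{eq:div}
w_{i-1}^{d_i}\in(w_i)\qquad\text{and}\qquad w_{i-1}^p\in w_i\cdot(X_1,\dots,X_r).
\end{equation}
It suffices to check this for $1\le i\le r$, with $w_0$ replaced by its divisor $w_r$. Then $d_i\deg_jw_{i-1}=\deg_jw_i$ if $j\not\equiv i-1$, while $\deg_jw_{i-1}=D\ge\deg_jw_i$ if $j\equiv i-1$.

\emph{The ring.} Let $L$ be the $E_0$-algebra carrying the universal Drinfeld level structure $\phi$ on $F$ with source $\Fp^n$. Thus
\begin{equation}\label{eq:level}
[p](\xi)\sim\prod_{v\in\Fp^n}(\xi-\phi(v)).
\end{equation}
The ring $L$ is complete regular local, and the values $z_1,\dots,z_n$ of $\phi$ on the standard basis form a regular system of parameters \cite[Proposition 4.3]{Drinfeld}. Let $\Lambda$ be the quotient of $L[[X_1,\dots,X_r]]$ by the relations
\[z_1=\dots=z_h=0,\qquad z_{h+i}=w_i^{1/((p-1)p^{h+i-1})}\quad(1\le i\le r).\]
It is regular with parameters $X_j$, and it has characteristic $p$ if $h>0$. Let $G$ be the formal group law obtained from $F$ over $\Lambda$.

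Let $V_l\subset\Fp^n$ be spanned by the first $l$ basis vectors. By \eqref{eq:div}, $z_j\in z_l\nn$ whenever $j<l$ and $h<l$. Hence $\phi(v)\sim z_l$ for $v\in V_l\setminus V_{l-1}$ and $l>h$. By \eqref{eq:level}, the lowest term of $[p]_G(\xi)$ is a unit times $w\xi^q$. Moreover, all terms of degree at most $p^{n-1}$ are divisible by $z_n^{p^n-p^{n-1}}=w_r$. It follows that any point $\gamma$ with $\gamma^*F\cong G$ satisfies the conditions in (4), as well as $\gamma(\mm)\subset(w_r)$.

\emph{The isogenies.} Recall that the quotient of a formal group by a finite subgroup exists, and is determined up to isomorphism by the divisor of the subgroup \cite[Proposition 4.4]{Drinfeld}, \cite[Theorem 19]{Strickland}. For $0\le i\le r$ let $G_i=G/V_{h+i}$. Then $G_r\cong G$, and $G_0$ is the Frobenius twist $G^{(q)}$. When $h=0$, Frobenius twists are to be read as the identity. The isogeny $G_{i-1}\to G_i$ is the quotient by a point of order $p$ whose coordinate is a unit times
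\[\prod_{v\in V_{h+i-1}}(z_{h+i}+_G\phi(v))\sim z_{h+i}^{p^{h+i-1}}=w_i^{1/(p-1)}.\]
Extend the chain to $i\le0$ by $G_{i-r}=G_i^{(q)}$. The description of the kernels persists. Since $\Lambda$ is a domain, each of these nonzero $p$-torsion points is a root of $\pp$.

\emph{The points.} Let $\gamma_{-M}$ be the structure map $E_0\to\Lambda$ followed by the $q^{1+M/r}$th power map. Then $\gamma_{-M}^*F\cong G_{-M}$ and $\gamma_{-M}(\mm)\subset(w_{-M})$.

Suppose we have $\gamma_{i-1}$ with $\gamma_{i-1}^*F\cong G_{i-1}$ and $\gamma_{i-1}(\mm)\subset(w_{i-1})$. Transport the generator of the kernel of $G_{i-1}\to G_i$ along this isomorphism to obtain $\zeta_i\sim w_i^{1/(p-1)}$, and put $\gamma_i=\gamma_{i-1}^{\zeta_i}$. By Lemma \ref{lem:P}(1), $\gamma_i^*F\cong G_i$. For $b\in\mm$ we have $\gamma_{i-1}(b)^p\in w_i\nn$ by \eqref{eq:div}, so Lemma \ref{lem:P}(2) and (3) give property (2). This completes the induction. Property (3) follows from \eqref{eq:div}, and (4) from $G_r\cong G$.
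\end{proof}

\section{The weight $p$ power operation in a $D_{p,J}$-algebra}\label{sec:power}

We now explain what it means for a spectrum to satisfy a relation at a point $\gamma$, and how relations move along isogenies.

\begin{cnv}
For a sequence $\mathbf{f}=(f_1,\dots,f_l)$ of homotopy classes of an $\EE_\infty$-ring $B$, we write $B/\mathbf{f}$ for the tensor product over $B$ of their cofibers. A map of $B$-modules under $B$ is called \emph{unital}. There is a unital map from $B/\mathbf{f}$ to any $B$-algebra in which the $f_i$ vanish. If $B$ has even homotopy and $\mathbf{f}$ is a regular sequence, then $B/\mathbf{f}$ admits an $\EE_1$-$B$-algebra structure \cite[\S3]{Angeltveit}.
\end{cnv}

For a monomial $y\in\Lambda$, put
\[\Lambda_y=\Lambda/(X_j^{1+\deg_jy})_{1\le j\le r},\qquad C_y=E[x_1,\dots,x_r]/(x_j^{1+\deg_jy})_{1\le j\le r}.\]
Thus $y$ spans the socle of $\Lambda_y$, and a monomial is nonzero in $\Lambda_y$ exactly when it divides $y$. We give $C_y$ the $\EE_\infty$-structure that it has as the $E$-linearization of a pointed commutative monoid. For a monomial $\mu$ in the $X_j$, we write $\mu(x)$ for the same monomial in the $x_j$.

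A point $\gamma$ extends to a surjection $\gamma:E_0[[x_1,\dots,x_r]]\to\Lambda$ with $x_j\mapsto X_j$. Its kernel is generated by any $n$ of its elements that, together with the $x_j$, generate the maximal ideal. Such elements form a regular sequence $\mathbf{f}$ in $\pi_0C_y$.

\begin{dfn}
A \emph{model} of $(\gamma,y)$ is an $\EE_1$-$C_y$-algebra $Y$ with even homotopy, such that $\pi_0C_y\to\pi_0Y$ is identified with $\gamma:\pi_0C_y\to\Lambda_y$. A ring spectrum $R$ \emph{kills} $(\gamma,y)$ if $y\in\pi_0Y$ maps to zero in $\pi_0(R\otimes Y)$.
\end{dfn}

The quotient $C_y/\mathbf{f}$ is a model, and it admits a unital equivalence of modules to any other model. So the choice of $Y$ is immaterial. The main result of this section is the following.

\begin{thm}\label{thm:step}
Let $\gamma$ and $\gamma'=\gamma^\zeta$ be points, where $\zeta$ is a unit times the square of a nonconstant monomial. Let $\mu\sim\zeta^{p-1}$ and $\omega\sim\zeta^{\lceil(p-1)/2\rceil}$ be monomials, and suppose that $\gamma'(u_{n-1})\sim\mu$ and $\gamma'(\mm)\subset(\mu)$. Let $R$ be a $D_{p,J}$-algebra that kills $(\gamma',y)$, for a monomial $y$ divisible by $\mu$.
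\begin{enumerate}
\item If $\gamma(\mm)\subset(\zeta)$ and $\zeta^J=0$ in $\Lambda_{y/\omega}$, then $R$ kills $(\gamma,y/\omega)$.
\item If $p=2$, $\gamma(\mm)\subset\mu^{1/2}\nn$ and $\zeta^J=0$ in $\Lambda_y$, then $R$ kills $(\gamma,y)$.
\end{enumerate}
\end{thm}

The difficulty is that a relation in $R\otimes Y$ gives a relation involving the $p$th tensor power of $Y$, which we must compare with another Koszul complex. The general comparison, Lemma \ref{lem:dual} below, costs one Euler class for each of the $n$ generators. We will choose generators so that all but one or two are covered by Lemma \ref{lem:split}, which costs nothing. The variables $x_j$ also cost nothing, because $C_y$ is free over $E$.

\begin{cnv}
Equivariant objects are functors out of $BC_p$. We write $M^e$ for the underlying object of $M$, and $\pi_VM$ for the group of equivariant homotopy classes $S^V\to M$. Let $\rho=1+\rb$ be the real regular representation, and let $a:S^0\to S^{\rb}$ be the inclusion. Let $Q$ be the cofiber of $(C_p)_+\to S^0$, so that $Q=S^{\rb}$ when $p=2$.

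A module over an equivariant ring is \emph{induced} if it is induced from a module over the underlying ring. An induced module $I$ is also coinduced, so $\pi_VI\to\pi_*I^e$ is injective. Since $S^0\to Q^e$ is null, every map $I\to M$ becomes null in $Q\otimes M$.

Given an $\EE_\infty$-ring $\cE$, we write $N(M)=M^{\otimes_\cE p}$ with its permutation action. For an $\EE_\infty$-$\cE$-algebra $B$, this is a symmetric monoidal functor from $B$-modules to equivariant $N(B)$-modules. It sends $f\in\pi_0B$ to a class $P(f)\in\pi_0N(B)$. The operation $P$ is multiplicative, and additive modulo transfers. Undecorated tensor products of $\cE$-modules are taken over $\cE$.
\end{cnv}

\begin{lem}\label{lem:dual}
For $f\in\pi_0B$ there are maps $\delta$ and $\delta^\vee$ of equivariant $N(B)$-modules making the following diagram commute, up to units:
\[
\begin{tikzcd}
N(B)\arrow{r}\arrow[equal]{d} & N(B)/P(f)\arrow{r}\arrow{d}{\delta} & S^1\otimes N(B)\arrow{d}{a}\\
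N(B)\arrow{r}\arrow{d}{a} & N(B/f)\arrow{r}\arrow{d}{\delta^\vee} & S^\rho\otimes N(B)\arrow[equal]{d}\\
S^{\rb}\otimes N(B)\arrow{r} & S^{\rb}\otimes N(B)/P(f)\arrow{r} & S^\rho\otimes N(B).
\end{tikzcd}
\]
Here the middle row is $N$ applied to $B\to B/f\to\Sigma B$.
\end{lem}

\begin{proof}
Since $N(0)=0$, there is a natural map $\mathrm{cofib}\,N(g)\to N(\mathrm{cofib}\,g)$ for every map $g$ of $B$-modules. For $g=f$ this is $\delta$, and for $g:B\to0$ it is the diagonal $a:S^1\to S^\rho$ tensored with $N(B)$. Naturality gives the upper squares. The dual of $B/f$ is $\Sigma^{-1}B/f$, and duality exchanges the unit with the boundary map. The same holds for $N(B)/P(f)$. Dualizing the upper squares and tensoring with $S^\rho$ therefore gives the lower squares.
\end{proof}

The next lemma is a variant of \cite[Lemma 3.7]{Hahn}, and uses the same cell structure. It requires no sparsity of homotopy groups.

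\begin{lem}\label{lem:split}
Let $A$ be an equivariant $\EE_1$-$\cE$-algebra, and put $\cA=N(B)\otimes A$. Suppose that $f\in\pi_0B$ maps to zero in $\pi_0(B\otimes A^e)$. Then there is a class $\theta(f)\in\pi_{\rb}\cA$, with trivial underlying class and with $a\theta(f)=P(f)$, and a unital equivalence of right $\cA$-modules
\[N(B/f)\otimes A\simeq\cA/\theta(f)\oplus I\]
with $I$ induced. It is compatible with the projections of both sides to the top cell $S^\rho\otimes\cA$.
\end{lem}

\begin{proof}
The two cells of $B/f$ give a filtration $\cA=F_0\to\dots\to F_p=N(B/f)\otimes A$. The quotient $F_i/F_{i-1}$ has one cell for each subset $U\subset C_p$ of size $i$. It is induced for $0<i<p$, and it is $S^\rho\otimes\cA$ for $i=p$.

Each of the $p$ copies of $f$ vanishes in $\pi_0\cA^e$. Non-equivariantly, the top cell therefore splits off the tensor product of the factors indexed by any subset $U$. Choose such a splitting for one $U$ in each orbit of proper nonempty subsets, and induce. We obtain an equivariant map $I\to F_{p-1}$ with $I$ induced, and $\cA\oplus I\to F_{p-1}$ is an equivalence on associated graded objects.

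The last attaching map $S^{\rb}\to F_{p-1}\simeq\cA\oplus I$ is non-equivariantly null. So its component in $I$ is null, and we define $\theta(f)$ to be its component in $\cA$. The map $\delta$ of Lemma \ref{lem:dual} compares this attaching map with $P(f)$, and shows that $a\theta(f)=P(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
\emph{Step 1: coefficient rings.} Let $\cE=E[[X_1,\dots,X_r]]$ be the completed monoid algebra, so that $P(X_j)=X_j^p$. Put $\cZ=\cE^{BS^1}$. Restriction along $C_p\subset S^1$ gives a map $\cZ\to\cE^{BC_p}$, or equivalently an equivariant $\EE_\infty$-map $\cZ\to\cE$. For a perfect $\cZ$-module $\tilde M$, let $M$ denote the equivariant $\cE$-module $\tilde M\otimes_\cZ\cE$. Then
\begin{equation}\label{eq:fixed}
M^e=\tilde M/z,\quad M^{hC_p}=\tilde M/[p](z),\quad(Q\otimes M)^{hC_p}=\tilde M/\pp(z),\quad M^W=M/z^J.
\end{equation}
Indeed, it suffices to treat $\tilde M=\cZ$, where these follow from Gysin sequences and the formula for the transfer.

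Suppose that $\tilde M$ is even and that $\pp(z)$ annihilates its homotopy groups. Then we have natural identifications
\begin{equation}\label{eq:groups}
\pi_0M\cong\pi_1M\cong\pi_0(Q\otimes M)\cong\pi_{\rb}M\cong\pi_0\tilde M,
\end{equation}
under which $a:\pi_{\rb}M\to\pi_0M$ is a unit times $z^{\lceil(p-1)/2\rceil}$. For odd $p$, the statements about $\rb$ follow from the Thom isomorphism. For $p=2$ they hold because $(S^{-\rb}\otimes\cE)^{hC_2}$ is the fiber of $\cZ/[2](z)\to\cZ/z$.

Map $\pi_0\cZ=E_0[[X_1,\dots,X_r,z]]$ onto $\Lambda$ by $\gamma$, $X_j\mapsto X_j$ and $z\mapsto\zeta$. The kernel is generated by a regular sequence, so $\Lambda$ is realized by an even $\EE_1$-$\cZ$-algebra $\tilde A$ that is perfect as a module. Let $A$ be the associated equivariant algebra. Put
\[B=C_y\otimes_E\cE,\qquad\cA=N(B)\otimes A,\qquad\Gamma=\Lambda[x_1,\dots,x_r]/(x_j^{1+\deg_jy}).\]
Then $\pi_0(B\otimes A)=\Gamma=\pi_{\rb}(B\otimes A)$ and $\pi_0(B\otimes A^e)=\Gamma/\zeta$. Here $B$ has trivial action. Classes in the first two groups lift to $\pi_0B$ and $\pi_{\rb}B$, and we choose such lifts without changing notation. Note that $\zeta$ is not a zero-divisor in $\Gamma$.

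Make $C_y$ into an $\EE_\infty$-$B$-algebra by $X_j\mapsto x_j$, and put $\tilde T=C_y\otimes_\cE\tilde A$. This is a model of $(\gamma,y)$. The associated equivariant algebra $T$ receives a map from $B\otimes A$. On the groups \eqref{eq:groups}, this map is the quotient $\Gamma\to\Lambda_y$ by the ideal $\dd=(x_1-X_1,\dots,x_r-X_r)$.

\emph{Step 2: the diagonal.} The ring $N(B)$ is free over $\cE$ on $p$-tuples of monomials in the $x_j$. The diagonal of pointed monoids gives an equivariant $\EE_\infty$-$\cE$-algebra map $B\to N(B)$ with $x_j\mapsto P(x_j)$. We use it to regard equivariant $N(B)$-modules as $B$-modules.

As a $B$-module, $N(B)$ is graded by the quotient of $(\mathbb{Z}^r)^p$ by its diagonal. The part of degree zero is $B$, and $C_p$ freely permutes the other degrees. Thus $N(B)$ is the sum of $B$ and an induced $B$-module. Let $\pr:N(B)\to B$ be the projection. This decomposition is compatible with passage to quotients of $B$ by monomial ideals in the $x_j$.

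Call a class in $\pi_V\cA$ \emph{diagonal} if it lies in the summand $\pi_V(B\otimes A)$. Since the complement is induced, this can be checked on underlying classes. Because $\pp(\zeta)=0$, the kernel of $\pr:\pi_0\cA\to\Gamma$ is exactly the transfer ideal. Hence
\[\Pb=\pr\circ P:\pi_0B^e\to\Gamma\]
is a ring homomorphism. It restricts to $\gamma'$ on $E_0$, and it sends $x_j\mapsto x_j$ and $X_j\mapsto X_j^p$. In particular, $\Pb(g)\equiv\gamma'(g)$ modulo $\dd$ for $g\in E_0[[x_1,\dots,x_r]]$.

\emph{Step 3: a choice of generators.} Write $t=u_{n-1}$. Choose $g_0,\dots,g_{n-2}$ and a unit $\eta$ in $E_0[[x_1,\dots,x_r]]$ with $\gamma'(g_\alpha)=\gamma'(u_\alpha)/\gamma'(t)$ and $\gamma'(\eta)=\mu/\gamma'(t)$. Put
\[f_\alpha=u_\alpha-tg_\alpha\quad(0\le\alpha\le n-2),\qquad f=t\eta-\mu(x),\qquad\hat y=t\eta\cdot(y/\mu)(x).\]
Then $C_y/(f_0,\dots,f_{n-2},f)$ is a model of $(\gamma',y)$, in which $\hat y$ represents $y$. In case (1), let $Y=B/(f_0,\dots,f_{n-2},f)$. We have:
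\begin{enumerate}
\item[(a)] $\hat y$ maps to zero in $\pi_0(R\otimes Y)$.
\item[(b)] $\Pb(f_\alpha)\in\mu\dd$, $\Pb(f)\in\dd$, and $\Pb(\hat y)\equiv y$ modulo $\dd$.
\item[(c)] In $\pi_0(B\otimes A^e)=\Gamma/\zeta$, the classes $f_\alpha$ and $\hat y$ map to zero, and $f$ maps to $-\mu(x)$.
\end{enumerate}
The first part of (b) holds because $\Pb(f_\alpha)=\gamma'(t)\bigl(\gamma'(g_\alpha)-\Pb(g_\alpha)\bigr)$. Only (c) uses the hypothesis $\gamma(\mm)\subset(\zeta)$.

In case (2), we adjoin one more generator $\nu=t\eta-\mu^{1/2}$, where $\mu^{1/2}$ is a monomial in the variables $X_j$ of $\cE$, and let $Y=B/(f_0,\dots,f_{n-2},f,\nu)$. We have $\Pb(\nu)=\gamma'(t)\bigl(\Pb(\eta)-\gamma'(\eta)\bigr)\in\mu\dd$. The hypothesis $\gamma(\mm)\subset\mu^{1/2}\nn$ shows that the image of $\nu$ in $\Gamma/\zeta$ is a unit times $\mu^{1/2}$, and so divides the image of $\mm$. We may therefore subtract multiples of $\nu$ from $f_\alpha$, $f$ and $\hat y$ to arrange (c). This preserves (b). It changes neither $Y$ as a module under $B$ nor the class of $\hat y$ in it, since $\nu$ is not a zero-divisor and so $B/\nu$ is a $B$-algebra. Thus (a)--(c) hold in case (2) as well.

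By (c), the class $P(f)\in\pi_0\cA$ is diagonal. In case (2), the underlying class of $P(\nu)$ is a multiple of $\mu\sim\zeta$. So it is zero, and $P(\nu)$ is diagonal too. Lemma \ref{lem:split} provides diagonal classes $\theta(f_\alpha)$ and $\theta(\hat y)$. Since $\omega\theta(f_\alpha)\sim\Pb(f_\alpha)\in\mu\dd$, we have $\theta(f_\alpha)\in\dd$.

\emph{Step 4: the norm of the relation.} By (a) there is a unital map $B/\hat y\to R\otimes Y$. Applying $N$ and the $D_{p,J}$-structure gives a unital map
\[N(B/\hat y)\otimes A\to R^{\otimes p}\otimes N(Y)\otimes A\to R^W\otimes N(Y)\otimes A.\]
By Lemma \ref{lem:split}, $\theta(\hat y)$ vanishes in the source. Hence
\begin{equation}\label{eq:relation}
\theta(\hat y)=0\quad\text{in }\pi_{\rb}\bigl(R^W\otimes N(Y)\otimes A\bigr).
\end{equation}

Let $Z=N(B/f)\otimes A$ in case (1), and $Z=N(B/(f,\nu))\otimes A$ in case (2). Apply Lemma \ref{lem:split} to each $f_\alpha$ in turn, projecting away from the induced summands. Since the $\theta(f_\alpha)$ vanish in $T$, we obtain unital $B$-linear maps
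\begin{equation}\label{eq:eliminate}
N(Y)\otimes A\to Z\otimes_BB/(\theta(f_0),\dots,\theta(f_{n-2}))\to Z\otimes_BT.
\end{equation}

\emph{Step 5: the remaining generators.} In case (1), put $y'=y/\omega$. In case (2), put $y'=y$. Let $\tilde T'=C_{y'}\otimes_\cE\tilde A$, a model of $(\gamma,y')$ that receives an algebra map from $\tilde T$. Multiplication by $(y/y')(x)$ gives a $B$-module map $T'\to T$, inducing an injection $\Lambda_{y'}\to\Lambda_y$. We claim that there is an equivariant $B$-linear map
\[\Psi:Z\to S^{\rb}\otimes Q\otimes T'\]
whose composite to $S^{\rb}\otimes Q\otimes T$ sends the unit to the image of $a$.

In case (2), apply $\delta^\vee$ to both $f$ and $\nu$. As $P(f)$ and $P(\nu)$ are diagonal and vanish in $T$, we obtain
\[Z\to S^{2\rb}\otimes N(B)\otimes_BB/(\Pb(f),\Pb(\nu))\otimes A\to S^{2\rb}\otimes N(B)\otimes_BT\xrightarrow{\pr}S^{2\rb}\otimes T.\]
Since $Q=S^{\rb}$, this is the required map.

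In case (1), choose a unital map of right $B\otimes A$-modules $\kappa:(B\otimes A)/\Pb(f)\to T$, and form
\[\Phi:Z\xrightarrow{\delta^\vee}S^{\rb}\otimes N(B)\otimes_B(B\otimes A)/\Pb(f)\xrightarrow{\kappa}S^{\rb}\otimes N(B)\otimes_BT\xrightarrow{\pr}S^{\rb}\otimes T.\]
It sends the unit to $a$. Let $\bar B$ be the pointed monoid algebra obtained from $B$ by discarding all monomials divisible by $\omega(x)$. The cofiber of $T'\to T$ is $\bar T=\bar B\otimes_BT$. It is associated to an even $\cZ$-module with $\pi_0$ equal to $\Lambda_y/\omega$. To construct $\Psi$, it suffices to show that, for a suitable $\kappa$, the map $\Phi$ becomes null in $S^{\rb}\otimes Q\otimes\bar T$.

The first two maps defining $\Phi$ are $N(B)$-linear, and $\pr$ is compatible with $B\to\bar B$. So the composite of $\Phi$ with $T\to\bar T$ factors through a map of right $\bar B\otimes A$-modules
\[\bar\Phi:N(\bar B/f)\otimes A\to S^{\rb}\otimes\bar T.\]
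In $\bar B$ we have $f=t\eta$, which vanishes in $\bar B\otimes A^e$. Lemma \ref{lem:split} now applies to $f$. Together with Step 2, it gives a decomposition
\[N(\bar B/f)\otimes A\simeq(\bar B\otimes A)/\theta\oplus I',\]
where $I'$ is induced and $\theta$ is a diagonal class with $\omega\theta\sim\Pb(t\eta)\sim\mu$. The restriction of $\bar\Phi$ to $I'$ becomes null after tensoring the target with $Q$. It remains to treat the first summand.

If $p=2$, then $\omega=\mu$, so $\theta$ is a unit multiple of the generator in \eqref{eq:groups}. That generator is $a:S^{\rb}\to S^{2\rb}$ followed by a Thom isomorphism. Its cofiber is induced, and we are done.

If $p$ is odd, $\bar\Phi$ sends the unit to $a$, which is zero because $\omega=0$ in $\Lambda_y/\omega$. On the first summand, $\bar\Phi$ therefore factors through the top cell by a class $\tau\in\pi_\rho(S^{\rb}\otimes\bar T)=\pi_1\bar T$. We may alter $\kappa$ on the $1$-cell by any element of $\pi_1T$. By the lower right square of Lemma \ref{lem:dual}, this alters $\tau$ by a unit times the image of that element. The map $\pi_1T\to\pi_1\bar T$ is surjective by \eqref{eq:groups}, so we can arrange that $\tau=0$. This proves the claim.

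\emph{Step 6: conclusion.} Compose \eqref{eq:eliminate} with $\Psi$ and the action of $T$ on $T'$, to obtain a $B$-linear map
\[N(Y)\otimes A\to S^{\rb}\otimes Q\otimes T'.\]
It sends $\theta(\hat y)$ to a class in $\pi_0(Q\otimes T')=\Lambda_{y'}$ whose image in $\Lambda_y$ is a unit times $a\theta(\hat y)=\Pb(\hat y)=y$. This class is therefore a unit times $y'$. By \eqref{eq:relation}, it vanishes in
\[\pi_0(R^W\otimes Q\otimes T')=\pi_0\bigl(R\otimes\tilde T'/(\pp(z),z^J)\bigr).\]
Here we use \eqref{eq:fixed}, and we may take $R$ outside the homotopy fixed points because $W$ is a finite free $C_p$-complex. Both $\pp(z)$ and $z^J$ vanish in the $\cZ$-algebra $\tilde T'$, so $\tilde T'\to\tilde T'/(\pp(z),z^J)$ has a retraction. Thus $y'$ vanishes in $\pi_0(R\otimes\tilde T')$, and $R$ kills $(\gamma,y')$.
\end{proof}

\section{Iterating the power operation}\label{sec:end}

We first combine the two preceding sections, and then translate the result into a statement about $\EE_m$-rings.

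\begin{proof}[Proof of Theorem \ref{thm:main-ii}]
Let $R$ be a $D_{p,J}$-algebra of $v_h$-exponent at most $k$. It is $K(h)$-acyclic, so fix $n>h$. Take the chain of Proposition \ref{prop:chain}, with $M/r$ larger than the total degree of $w^k$.

We begin by showing that $R$ kills $(\gamma_r,w^k)$. Let $Y$ be a model. The ideal $I_h$ is invariant and vanishes in $\pi_*Y$, so it vanishes in the $MU$-algebra $MU\otimes Y$. We thus have a unital $MU$-linear map $MU/I_h\to MU\otimes Y$. Its composite with $MU\otimes Y\to E\otimes Y\to Y$ sends $v_h^k$ to a unit times $\gamma_r(u_h)^k\sim w^k$. Tensoring with $R$ proves the assertion.

Now suppose that $R$ kills $(\gamma_i,y)$, where $i>-M$ and $y$ divides $w^k$, and suppose that $w_i$ divides $y$. By Proposition \ref{prop:chain}(5), there is a $j$ with $\deg_jy<ks\deg_jw_i$. If $p=2$, the exponent of $X_j$ in $\zeta_i^J$ is $J\deg_jw_i>\deg_jy$, so $\zeta_i^J=0$ in $\Lambda_y$. If $p$ is odd, the exponent of $X_j$ in $\zeta_i^Jw_i^{1/2}$ is
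\[\Bigl(\frac{J}{p-1}+\frac12\Bigr)\deg_jw_i\ge ks\deg_jw_i>\deg_jy,\]
so $\zeta_i^J=0$ in $\Lambda_{y/w_i^{1/2}}$. In either case Theorem \ref{thm:step} applies, and $R$ kills $(\gamma_{i-1},y')$ for a divisor $y'$ of $y$. By Proposition \ref{prop:chain}(3), $y'$ is a proper divisor at least once in every $r$ steps.

By the choice of $M$, this process must stop before the chain ends. So $R$ kills some $(\gamma_i,y)$ with $i>-M$ and with $w_i$ not dividing $y$. Then $\gamma_i(\mm)\subset(w_i)$ vanishes in $\Lambda_y$. Hence $K\otimes_EC_y$ is a model of $(\gamma_i,y)$, where $K=E/(u_0,\dots,u_{n-1})$. Projecting to the coefficient of $y(x)$ shows that the unit of $R\otimes K$ is null. Therefore $R\otimes K=0$, and $K$ has the Bousfield class of $K(n)$.
\end{proof}

\begin{lem}\label{lem:Em}
For $m\ge2$, an $\EE_m$-ring admits a $D_{p,J}$-algebra structure, where $J=\lfloor m/2\rfloor$ if $p=2$ and $J=(m-1)(p-1)/2$ if $p$ is odd.
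\end{lem}

\begin{proof}
Let $\mathcal{C}=\Sigma^\infty_+\mathrm{Conf}_p(\mathbb{R}^m)$. An $\EE_m$-ring $R$ has an equivariant structure map $\mathcal{C}\otimes R^{\otimes p}\to R$ compatible with units. So it suffices to lift $\Sigma^\infty_+W\to\Sph$ equivariantly to $\mathcal{C}$. For $p=2$, the configuration space is equivalent to $S^{m-1}$ with the antipodal action, which contains $W$.

Let $p$ be odd. The fiber of $\mathcal{C}\to\Sph$ is non-equivariantly a sum of spheres of dimensions $j(m-1)$, for $1\le j\le p-1$. Its homology in degree $j(m-1)$ is a sum of free abelian groups indexed by the partitions of $\{1,\dots,p\}$ into $p-j$ blocks, and these are permuted in the evident way \cite[Part III]{CLM}. For $j<p-1$, the group $C_p$ acts freely on the partitions.

Choose one partition in each of these free orbits, and let $U$ be a sum of spheres realizing the corresponding homology. Realize its inclusion into the fiber, and the projection from $\mathcal{C}$, by maps of spectra. Their adjoints are equivariant maps
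\[(C_p)_+\otimes U\to\mathcal{C}\to(C_p)_+\otimes U\]
whose composite is a homology isomorphism. So $\mathcal{C}$ has a complementary summand $\mathcal{C}'$ for which the fiber of $\mathcal{C}'\to\Sph$ is $(m-1)(p-1)$-connective. Since $W$ is a free complex of smaller dimension, the lift exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $m\ge2ks$, then the integer $J$ of Lemma \ref{lem:Em} satisfies the hypothesis of Theorem \ref{thm:main-ii}. At every prime we have $2ks\le6k$.
\end{proof}

To reach the optimal value at large primes, we use Serre's splitting of the loop space of an even sphere. The same device is used in \cite[\S3]{HahnEn} to improve the lower bound.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The upper bounds follow from Theorem \ref{thm:main} with $h=0$. For odd $p$, Hahn constructs at every height $n$ an $\EE_{2k-1}$-ring with $p^k=0$ that is not $K(n)$-acyclic \cite[Theorem 1.5]{HahnEn}. This is the lower bound.

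We next show that $f_p(k,n)$ is even for odd $p$, and for this we may $p$-complete. Let $R_m$ be the free $\EE_m$-ring with $p^k=0$, so that $f_p(k,n)$ is the least $m$ for which $R_m$ is $K(n)$-acyclic. By \cite[Theorem 4.10]{ACB}, $R_m$ is the Thom spectrum of the $m$-fold loop map $\Omega^mS^{m+1}\to BGL_1(\Sph)$ determined by $1+p^k$. The suspension and the Whitehead square give a $p$-local equivalence
\[\Omega^{2j}S^{2j+1}\times\Omega^{2j+1}S^{4j+3}\simeq\Omega^{2j+1}S^{2j+2}.\]
Hence $R_{2j+1}\simeq R_{2j}\otimes R'$. By the same theorem, $R'$ is the free $\EE_{2j+1}$-ring in which a certain class in $\pi_{2j+1}\Sph$ vanishes. That class has odd degree, so $R'$ admits a ring map to $MU$ and is not $K(n)$-acyclic. By the K\"unneth theorem, $R_{2j+1}$ is $K(n)$-acyclic if and only if $R_{2j}$ is. Thus $f_p(k,n)$ is even.

Finally, if $p>2k+1$, then $2k\frac{p-1}{p-2}\le2k+1$. So $f_p(k,n)$ is an even integer with $2k\le f_p(k,n)<2k+2$.
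\end{proof}

\end{document}
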